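\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\St}{\mathrm{St}}
\newcommand{\rist}{\mathrm{rist}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cor}{\operatorname{cor}}

\title{Random subgroups of $p$-adic automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
First, we show that two Haar-random elements of the group $\Gamma_p$ of $p$-adic automorphisms almost surely generate a subgroup whose closure has Hausdorff dimension~1. This confirms a conjecture of Ab\'ert and Vir\'ag. In fact, the logarithm of the index of its $n$th congruence quotient is only of order $n^2$. For a level-transitive random subgroup we find the exact asymptotics, by matching its layers with those of an explicit generalized iterated wreath product, and we show that no subgroup with the same number of generators does asymptotically better.

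Second, we show that the closure of a random subgroup of $\Gamma_p$ is almost surely a free pro-$p$ group. In particular $\Gamma_p$ has level-transitive free pro-$p$ subgroups of Hausdorff dimension~1.
\end{abstract}

\maketitle

\section{Introduction}

Hausdorff dimension entered profinite group theory through the work of Abercrombie \cite{Abercrombie} and of Barnea and Shalev \cite{BarneaShalev}, and it is now a standard measure of the size of closed subgroups of infinite index. A central example is the group $\Gamma_p$ of \textit{$p$-adic automorphisms}. It acts on the $p$-adic tree, and its quotient by the $n$th level stabilizer $\St(n)$ is a Sylow $p$-subgroup of $\mathrm{Sym}(p^n)$. For a closed subgroup $G\le\Gamma_p$ we set
$$c_n(G):=\log|\Gamma_p:G\,\St(n)|,$$
with logarithms in base $p$. As $\log|\Gamma_p:\St(n)|=(p^n-1)/(p-1)$, the Hausdorff dimension of $G$ is
$$\mathrm{hdim}_{\Gamma_p}(G)=\liminf_{n\to\infty}\Big(1-\frac{(p-1)\,c_n(G)}{p^n-1}\Big).$$

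Dixon \cite{Dixon} proved that two random permutations of large degree generate the alternating or the symmetric group with high probability. Bhattacharjee \cite{Bhattacharjee1} showed that iterated wreath products of alternating groups are topologically generated by two random elements with positive probability. Nothing of this kind can hold in $\Gamma_p$, which is not topologically finitely generated. Ab\'ert and Vir\'ag found the right substitute: \emph{three} random elements of $\Gamma_p$ almost surely generate a subgroup with 1-dimensional closure \cite[Theorem 7.2]{AbertVirag}. They conjectured that the third element is not needed.

\begin{Conjecture}[see {\cite[Conjecture 7.3]{AbertVirag}}]
\label{conj: AV}
Almost surely, the closure of the subgroup generated by two independent Haar-random elements of $\Gamma_p$ has Hausdorff dimension~1.
\end{Conjecture}

To our knowledge, the closest results since then are the following. Siegenthaler \cite{Siegenthaler} gave explicit finitely generated subgroups of $\Gamma_2$ with 1-dimensional closure. Glasner \cite{Glasner} proved for $p=2$ that, almost surely, every non-cyclic subgroup of the abstract group generated by finitely many random elements has a closure of \emph{positive} dimension. More recently Fari\~na-Asategui, Garaialde Oca\~na and Uria-Albizuri \cite{FGU} constructed 2-generated subgroups of dimension~1, as evidence for the conjecture.

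Throughout the paper $d\ge2$, and a \textit{random $d$-generated subgroup} is the closure of the subgroup generated by $d$ independent Haar-random elements of $\Gamma_p$. Conjecture~\ref{conj: AV} says that $c_n(G)=o(p^n)$ when $d=2$. We prove a far smaller bound.

\begin{Theorem}
\label{thm: conjecture}
Let $G$ be a random $d$-generated subgroup of $\Gamma_p$. Then almost surely $c_n(G)=O(n^2)$. In particular, Conjecture~\ref{conj: AV} holds for every prime $p$.
\end{Theorem}

Our approach has parallels with the work of Fari\~na-Asategui \cite{Farina} on restricted Hausdorff spectra. There the dimension is computed one level at a time. Groups $G_{\mathcal S}$ of prescribed dimension are built as iterated semidirect products, in which the full base group at each level is replaced by an invariant subgroup. These subgroups form the \textit{defining sequence} $\mathcal S$. They are chosen with the help of commutators in the wreath product of two cyclic groups, so as to contain a direct product of commutator submodules. The invariant subgroups belonging to a random group are not ours to choose, but the same commutators force them to contain such direct products, and this is enough to identify them.

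Let $V_j\cong\St(j)/\St(j+1)$ be the space of $\Fp$-valued functions on the $j$th level of the tree. The \textit{$j$th layer} $M_j(G)\le V_j$ of a subgroup $G$ is the image of $G\cap\St(j)$. For $k\le j$, let $V_{j,k}\le V_j$ consist of the functions whose values below each vertex of level $k$ add up to zero. This subspace has codimension $p^k$. Finally, we put
$$f_d(n):=np^k-(d-1)\frac{p^{2k}-1}{p+1},\qquad\text{where }k\ge0\text{ is least with }n\le(d-1)p^k.$$
A random subgroup is level-transitive with positive probability, which is about $0.63$ for $p=d=2$; see \cite[Section 3]{AbertVirag}. In that case we determine almost all of its layers.

\begin{Theorem}
\label{thm: layers}
There is a constant $C$, depending only on $p$, with the following property. Let $G$ be a random $d$-generated subgroup of $\Gamma_p$. Almost surely, if $G$ is level-transitive then:
\begin{enumerate}[\normalfont(i)]
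\item for all large $k$ we have $M_j(G)=V_{j,k}$ whenever
$$(d-1)p^{k-1}+3k\le j<(d-1)p^k-k^C;$$
\item we have $c_n(G)=f_d(n)+O(n(\log n)^C)$.
\end{enumerate}
\end{Theorem}

Let $k(j)$ be the least $k\ge0$ with $j<(d-1)p^k$. The subspaces $V_{j,k(j)}$ are $\Gamma_p$-invariant, so they form a defining sequence $\mathcal S$ in the sense of \cite[Section 4]{Farina}. Part (i) says that $G$ and $G_{\mathcal S}$ have the same layers outside a very sparse set of levels. The ratio $(d-1)f_d(n)/n^2$ does not converge: it oscillates between $p/(p+1)$ and $(p+1)/4$. No choice of generators improves on the main term in (ii).

\begin{proposition}
\label{prop: lower bound}
Every closed subgroup $G\le\Gamma_p$ topologically generated by $d$ elements satisfies $c_n(G)\ge f_d(n)-O(n\log n)$, where the implied constant depends only on $p$ and $d$.
\end{proposition}

Thus the order of magnitude in Theorem~\ref{thm: conjecture} is sharp. Together with Theorem~\ref{thm: layers} this also solves an extremal problem for finite $p$-groups.

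\begin{corollary}
The least index of a $d$-generated subgroup in a Sylow $p$-subgroup of $\mathrm{Sym}(p^n)$ is $p^{f_d(n)+O(n(\log n)^C)}$.
\end{corollary}

The congruence quotients of a random subgroup contain very large rigid stabilizers, so one might expect the group itself to be weakly branch. The opposite is true. Bhattacharjee \cite{Bhattacharjee2} proved that random elements of $\Gamma_p$ generate a free \emph{abstract} group; see \cite{Abert,AbertVirag,FarinaRadi} for extensions. Those proofs treat countably many words one at a time, and so they do not describe the closure. Ab\'ert and Vir\'ag showed that every level-transitive 1-dimensional closed subgroup \emph{contains} a non-abelian free pro-$p$ group \cite[Section 9]{AbertVirag}. We show that a random subgroup \emph{is} one.

\begin{Theorem}
\label{thm: free}
Almost surely, a random $d$-generated subgroup $G\le\Gamma_p$ is a free pro-$p$ group of rank $d$, and no non-trivial element of $G$ fixes all the vertices below some vertex.
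\end{Theorem}

Level-transitive groups of positive dimension that are not weakly branch were constructed in \cite{FarinaQuestion}; those examples have non-trivial center. Theorems~\ref{thm: conjecture} and~\ref{thm: free} give examples of dimension~1 that are free pro-$p$.

All the proofs use one family of characters of the vertex stabilizers, obtained by adding the labels on a given level below the vertex. In a random subgroup these characters are independent and uniformly distributed. This is an abelian form of the observation in \cite[Section 3]{AbertVirag} that Schreier generators have independent random sections. Apart from standard facts on free pro-$p$ groups and their cohomology, the only result we quote is that a random subgroup has boundedly many orbits on each level.

\subsection*{\textit{\textmd{Organization}}}
Section~\ref{sec: background} sets up the characters and collects their basic properties. In Section~\ref{sec: pairs} we show that a random subgroup acts independently on any two subtrees. This yields a polynomial bound for $c_n(G)$, and already proves Conjecture~\ref{conj: AV}. In Section~\ref{sec: layers} we sharpen this bound and prove Theorems~\ref{thm: conjecture} and~\ref{thm: layers} and Proposition~\ref{prop: lower bound}. Section~\ref{sec: free}, which depends only on Section~\ref{sec: background}, contains the proof of Theorem~\ref{thm: free}.

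\subsection*{\textit{\textmd{Notation}}}
Groups act on the right. Homomorphisms of profinite groups are continuous, and commutator subgroups are closed. We write $A^{(i)}$ and $\gamma_i(A)$ for the derived and lower central series of $A$. In almost sure statements, implied constants and the meaning of ``large'' may depend on the sample.

\section{Background}
\label{sec: background}

\subsection{The $p$-adic tree and the group $\Gamma_p$}
The vertices of the tree are the finite words over $\Fp$, and the $k$th level $L_k$ is the set of words of length $k$. A vertex $w$ is \textit{below} $v$, and $v$ is an \textit{ancestor} of $w$, if $v$ is a prefix of $w$; we allow $w=v$. An element $g\in\Gamma_p$ is given by arbitrary \textit{labels} $g(v)\in\Fp$, through the rule $(vi)^g=v^g(i+g(v))$. It is Haar-random when its labels are independent and uniform.

We put $W_m:=\Gamma_p/\St(m)$. An element fixing $v$ induces an element of $\Gamma_p$ on the subtree below $v$, its \textit{section} at $v$. The image of the section in $W_m$ is the \textit{section of depth $m$}. Let $\rist(v)\cong\Gamma_p$ be the group of elements all of whose non-zero labels lie below $v$. Then $\St(k)=\prod_{v\in L_k}\rist(v)$, and we define
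$$R_k:=\St(k)'=\prod_{v\in L_k}\rist(v)'.$$
The subgroups $R_k$ are normal in $\Gamma_p$ and decrease with $k$.

\subsection{Level sums and commutators}
For $v\in L_k$ and $j\ge k$, let $\sigma_j(g,v)$ be the sum of the labels $g(w)$ over all $w\in L_j$ below $v$. From $(gh)(w)=g(w)+h(w^g)$ we get
\begin{equation}
\label{eq: cocycle}
\sigma_j(gh,v)=\sigma_j(g,v)+\sigma_j(h,v^g).
\end{equation}
Hence $\chi_{j,v}:=\sigma_j(\,\cdot\,,v)$ is a \textit{character} of the stabilizer of $v$, that is, a homomorphism to $\Fp$. When $v$ is the root we write $\chi_j$. If $\eta$ is a character of a subgroup $Q$, we define the character $\eta^t$ of $t^{-1}Qt$ by $\eta^t(t^{-1}gt):=\eta(g)$. By \eqref{eq: cocycle},
\begin{equation}
\label{eq: conjugation}
(\chi_{j,v})^t=\chi_{j,v^t}.
\end{equation}
The following facts go back to Kaloujnine \cite{Kaloujnine}.

\begin{lemma}
\label{lem: commutators}
Let $m\ge1$.
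\begin{enumerate}[\normalfont(i)]
\item The map $(\chi_0,\dots,\chi_{m-1}):W_m\to\Fp^m$ is onto. Its kernel is $W_m'$, which is therefore the Frattini subgroup of $W_m$.
\item There is an isomorphism $\gamma_2(W_m)/\gamma_3(W_m)\to\Fp^{m-1}$ which sends each commutator $[g,h]$ to $\big(\chi_0(g)\chi_j(h)-\chi_j(g)\chi_0(h)\big)_{1\le j<m}$.
\item We have $\Gamma_p''\ge R_2$, and $\Gamma_p^{(i)}\ge R_{2i}$ for all $i\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by induction from $W_m=W_{m-1}\wr C_p$ and $(A\wr C_p)^{\mathrm{ab}}=A^{\mathrm{ab}}\times C_p$.

Let $a$ have label 1 at the root and 0 elsewhere, and write elements of $\St(1)$ as $p$-tuples. The subgroup $\Gamma_p'\le\St(1)$ contains all cyclic shifts of $(g,g^{-1},1,\dots,1)$, so it projects onto $\Gamma_p$ in each coordinate. Taking commutators with elements supported in one coordinate, we get first $\gamma_3(\Gamma_p)\ge R_1$ and then
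$$\Gamma_p''\ge[R_1,\Gamma_p']\ge\gamma_3(\Gamma_p)\times\dots\times\gamma_3(\Gamma_p)\ge R_2.$$
Applying this in each subtree gives $R_k'\ge R_{k+2}$, and (iii) follows.

For (ii) we may factor out the image of $R_1$, which lies in $\gamma_3(W_m)$. The quotient is $\Fp[\langle a\rangle]^{m-1}\rtimes\langle a\rangle$, and the coordinates of an element $h$ of the base have augmentations $\chi_1(h),\dots,\chi_{m-1}(h)$. If $J$ is the augmentation ideal, the second and third terms of the lower central series are the sums of $m-1$ copies of $J$ and of $J^2$. The space $J/J^2$ has basis $1-a$. The commutator induces an alternating bilinear map which vanishes on the base and sends $(a,h)$ to $h(1-a)$. This gives the stated formula.
\end{proof}

\subsection{Layers and Hausdorff dimension}
We identify $V_j$ with the group of elements of $\Gamma_p$ whose labels vanish outside $L_j$. For a closed subgroup $G$ let $t_j(G):=\dim V_j/M_j(G)$. Then
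$$c_n(G)=t_0(G)+\dots+t_{n-1}(G).$$
The sequence $\{s_n\}$ in the dimension formula of \cite[Section 3]{Farina} is $s_n=t_n-pt_{n-1}$. That formula needs a sign condition which is not available for random groups, so we work with the $t_j$ directly. By Lemma~\ref{lem: commutators}(i), the group $R_k$ consists of the elements of $\St(k)$ killed by all $\chi_{j,v}$ with $v\in L_k$. Therefore
\begin{equation}
\label{eq: consequence}
R_k\le G\,\St(n)\implies M_j(G)\ge V_{j,k}\ \text{ for }k\le j<n,\quad\text{and}\quad c_n(G)\le(n+1)p^k.
\end{equation}

\subsection{Characters of free pro-$p$ groups}
\label{subsec: characters}
From now on $F$ is the free pro-$p$ group on $a_1,\dots,a_d$ and $\rho:F\to\Gamma_p$ is a homomorphism with image $G$. We let $F$ act on the tree through $\rho$. We write $F_v$ for the stabilizer of $v$ and $N_k$ for the preimage of $\St(k)$. For a pro-$p$ group $P$, the space of its characters is $H^1(P)$. We put
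$$e(v):=|F:F_v|,\qquad e_k:=\min_{v\in L_k}e(v),\qquad H_v:=H^1(F_v).$$
The group $F_v$ is free pro-$p$, and $\dim H_v=(d-1)e(v)+1$ by the Schreier formula; see \cite{RibesZalesskii}. We regard the $\chi_{j,v}$ as elements of $H_v$. If $v\in L_k$, all the children of $v$ have the same stabilizer $\ker\chi_{k,v}$, a normal subgroup of index 1 or $p$ in $F_v$.

\begin{lemma}
\label{lem: restriction}
Let $Q\le P$ be open subgroups of $F$.
\begin{enumerate}[\normalfont(i)]
\item The kernel of the restriction $H^1(P)\to H^1(Q)$ has dimension at most $\log|P:Q|$.
\item If $|P:Q|=p$, the image of the restriction has dimension $\dim H^1(P)-1$ and has codimension at most 1 in the space $H^1(Q)^P$ of invariant characters. In particular $\dim H^1(Q)^P\le\dim H^1(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel in (i) is dual to $P/Q\Phi(P)$. Part (ii) is the inflation--restriction sequence, as $H^1(C_p,\Fp)$ and $H^2(C_p,\Fp)$ are 1-dimensional.
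\end{proof}

Let $X$ be a finite transitive $F$-set and let $x\in X$. The Schreier graph of $X$ has an \textit{$a_i$-edge} from $u$ to $u^{a_i}$ for each $u\in X$ and each $i$. A \textit{cochain} is an $\Fp$-valued function on the edges. Summing along closed paths at $x$ identifies the space of cochains modulo coboundaries with the space of characters of the stabilizer of $x$. If a cochain represents $\eta$ at $x$, then it represents $\eta^t$ at $x^t$. Pulling back cochains along a map of $F$-sets corresponds to restricting characters.

\subsection{Random subgroups}
When $G$ is random, the elements $\rho(a_i)$ are independent and Haar-random. Let $\mathcal F_k$ be the $\sigma$-algebra generated by their labels at the levels less than $k$. It determines the action of $F$ on $L_k$, and hence the groups $N_k$ and $F_v$ for $v\in L_k$.

\begin{lemma}
\label{lem: uniform}
Let $h\ge k$ and condition on $\mathcal F_h$. If $v_1,\dots,v_s\in L_k$ lie in distinct orbits, then the characters $\chi_{j,v_i}\in H_{v_i}$, for $j\ge h$ and $1\le i\le s$, are independent and uniformly distributed.
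\end{lemma}

\begin{proof}
The numbers $\sigma_j(a_i,u)$, for $j\ge h$, $1\le i\le d$ and $u\in L_k$, are sums over disjoint non-empty sets of labels at levels at least $h$. So they are independent, uniform and independent of $\mathcal F_h$. For fixed $j$ they form a cochain on the Schreier graph of each orbit, which represents $\chi_{j,v}$ at $v$ by \eqref{eq: cocycle}. A uniform cochain gives a uniform character, and distinct orbits have disjoint sets of edges.
\end{proof}

We shall use that $a$ independent uniform vectors in $\Fp^b$ are linearly dependent with probability at most $p^{a-b}$, and fail to span with probability at most $p^{b-a}$. Let $z_k$ be the number of cycles of $a_1$ on $L_k$.

\begin{lemma}
\label{lem: orbits}
Almost surely there is $\mu>0$ such that $e_k=\mu p^k$ and $z_k\le k^2(3p/4)^k$ for all large $k$.
\end{lemma}

\begin{proof}
Ab\'ert and Vir\'ag \cite[Section 3]{AbertVirag} proved that, almost surely, the number of orbits on $L_k$ of the group generated by two random elements is bounded independently of $k$. The same then holds for $G$. This number is non-decreasing, so from some level on no orbit splits, and $e_{k+1}=pe_k$.

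Above a cycle of $a_1$ on $L_k$ there are $p$ cycles on $L_{k+1}$ if the labels along the cycle add up to zero, and one cycle otherwise. Hence $z_k$ has expectation $(2-1/p)^k\le(3p/4)^k$. The second claim follows from Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

By Lemma~\ref{lem: uniform}, the probability that $G$ is level-transitive is $\prod_{k\ge0}(1-p^{-(d-1)p^k-1})>0$.

\section{Independence on pairs of subtrees}
\label{sec: pairs}

The stabilizer of a deep vertex has many random generators, so it acts fully on many levels of the subtree below that vertex. The difficulty is that the actions on two subtrees in the same orbit are made of the same labels and could be tied together. In this section we rule this out.

\subsection{A rank estimate}
In this subsection $\rho$ is arbitrary. Let $x$ and $y=x^t$ be distinct vertices of $L_l$ in the same orbit $X$, and put $K:=F_x\cap F_y$. For $c\in\Fp$ consider the linear map
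$$\Delta_c:H_x\to H^1(K),\qquad\eta\mapsto(\eta-c\,\eta^t)|_K.$$

\begin{lemma}
\label{lem: rank}
We have $\rank\Delta_c\ge|X|/(8z_l)-3l$.
\end{lemma}

\begin{proof}
Put $D:=|F_x:K|$. We prove the two bounds
\begin{equation}
\label{eq: two bounds}
\rank\Delta_c\ge|X|/2-Dz_l\qquad\text{and}\qquad\rank\Delta_c\ge D/2-3l.
\end{equation}
The lemma follows from the first if $D\le|X|/(4z_l)$, and from the second otherwise.

\textit{First bound.} Let $Y$ be the orbit of the pair $(x,y)$. The first projection $Y\to X$ is $D$-to-one, so $a_1$ has at most $Dz_l$ cycles on $Y$. Given $\varphi:X\to\Fp$, let $\eta_\varphi\in H_x$ be represented by the cochain with value $\varphi(u)$ on the $a_2$-edge leaving $u$, and value 0 on the $a_i$-edges with $i\neq 2$. Then $\Delta_c\eta_\varphi$ is represented by the cochain $\widehat\varphi$ on the Schreier graph of $Y$ with value $\varphi(u)-c\varphi(v)$ on the $a_2$-edge leaving $(u,v)$, and value 0 on the other edges.

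If $\Delta_c\eta_\varphi=0$, then $\widehat\varphi$ is the coboundary of a function on $Y$. This function is constant on the cycles of $a_1$, so $\widehat\varphi$ lies in a fixed space of dimension at most $Dz_l$. Next suppose that $\widehat\varphi=0$. If $c=0$, then $\varphi=0$. If $c\neq0$, then $\varphi$ is determined by one value on each component of the graph with vertex set $X$ and edge set $Y$. Each component has at least two vertices, since $x\ne y$. Hence the kernel of $\varphi\mapsto\Delta_c\eta_\varphi$ has dimension at most $|X|/2+Dz_l$, which gives the first bound.

\textit{Second bound.} We may assume $D>1$. Let $x_i$ and $y_i=x_i^t$ be the ancestors of $x$ and $y$ at level $i$, and put $K_i:=F_{x_i}\cap F_{y_i}$ and $D_i:=|F_{x_i}:K_i|$. Then $D_0=1$ and $D_l=D$. Let $i$ be least with $D_i\ge D$, so that $D_i>D_{i-1}$. The group $K_{i-1}/K_i$ embeds in
$$F_{x_{i-1}}/F_{x_i}\times F_{y_{i-1}}/F_{y_i}.$$
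The two factors have the same order $e\in\{1,p\}$, while $|K_{i-1}:K_i|=eD_i/D_{i-1}>e$. So $e=p$ and the embedding is onto. Thus there is $s\in K_{i-1}$ which fixes $y_i$ but not $x_i$. It normalizes both $F_{x_i}$ and $K_i$.

Let $U_1\ge U_2$ be the spaces of those $\eta\in H_{x_i}$ for which $\eta-c\,\eta^t$ vanishes on $K$ and on $K_i$ respectively. Applying $\Delta_c$ to restrictions of characters of $F_{x_i}$ shows that $\rank\Delta_c\ge\dim H_{x_i}-\dim U_1$. As $|K_i:K|\le p^{2l}$, Lemma~\ref{lem: restriction}(i) gives $\dim U_1\le\dim U_2+2l$.

Now let $\eta\in U_2$. The character $\eta^t$ of $F_{y_i}$ is $s$-invariant because $s\in F_{y_i}$. Hence $\eta-\eta^s$ vanishes on $K_i$. Since $D_i\le p^l$, both parts of Lemma~\ref{lem: restriction} give
$$\dim U_2\le l+\dim(H_{x_i})^{s}\le l+\dim H_{x_{i-1}}.$$
Finally $e(x_i)\ge D_i\ge D$, because $D_i$ is the size of the $F_{x_i}$-orbit of $y_i$. Therefore
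\[
\rank\Delta_c\ge(d-1)(1-1/p)\,e(x_i)-3l\ge D/2-3l.\qedhere
\]
\end{proof}

\subsection{Two subtrees}
For the rest of this section $G$ is random. We put $m_l:=\lfloor(9/8)^l\rfloor$.

\begin{lemma}
\label{lem: pairs}
Almost surely the following holds for all large $l$. For any distinct $x,y\in L_l$, the sections of depth $m_l$ at $x$ and $y$ define a surjection $F_x\cap F_y\to W_{m_l}\times W_{m_l}$.
\end{lemma}

\begin{proof}
Write $m=m_l$ and $K=F_x\cap F_y$. By Lemma~\ref{lem: commutators}(i), it suffices that the $2m$ characters $\chi_{j,x}$ and $\chi_{j,y}$, for $l\le j<l+m$, are linearly independent on $K$.

Condition on $\mathcal F_l$ and put $r:=e_l/(8z_l)-3l$. Fix $\alpha,\beta\in\Fp^m$, not both zero, and let
$$\eta:=\sum_j\alpha_j\chi_{j,x},\qquad\eta':=\sum_j\beta_j\chi_{j,y}.$$
We claim that $\eta+\eta'$ vanishes on $K$ with probability at most $p^{-r}$. By symmetry we may assume $\alpha\ne0$, so that $\eta$ is uniform in $H_x$ by Lemma~\ref{lem: uniform}.

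If $y=x^t$ and $\beta=-c\alpha$ for some $c\in\Fp$, then $(\eta+\eta')|_K=\Delta_c\eta$ by \eqref{eq: conjugation}, and the claim follows from Lemma~\ref{lem: rank}. In the remaining cases, either $x$ and $y$ lie in distinct orbits or $\alpha$ and $\beta$ are linearly independent. Then $\eta$ is independent of $\eta'$, by Lemma~\ref{lem: uniform} and \eqref{eq: conjugation}. The restriction $H_x\to H^1(K)$ has rank at least $e_l-l\ge r$ by Lemma~\ref{lem: restriction}(i), so the claim holds again.

There are at most $p^{2l+2m}$ choices of $x,y,\alpha,\beta$. On the $\mathcal F_l$-measurable event $e_l/z_l\ge(6/5)^l$, the conclusion therefore fails at level $l$ with conditional probability at most
$$p^{\,5l+2(9/8)^l-(6/5)^l/8},$$
which is summable in $l$. By Lemma~\ref{lem: orbits}, almost surely this event holds for all large $l$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

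\subsection{From pairs to a whole level}
We now apply a standard commutator argument for subdirect products.

\begin{proposition}
\label{prop: polynomial}
There is an integer $b\ge1$, depending only on $p$, such that almost surely $R_{l(n)}\le G\,\St(n)$ for all large $n$, where $l(n):=\lfloor b\log n\rfloor$.
\end{proposition}

\begin{proof}
Let $l$ satisfy the conclusion of Lemma~\ref{lem: pairs}, and write $m=m_l$. Fix $x\in L_l$. For $Y\subseteq L_l\setminus\{x\}$, consider the elements of $N_l$ whose sections of depth $m$ are trivial at every vertex of $Y$. Let $S_Y\le W_m$ be the group of their sections of depth $m$ at $x$. Clearly $S_{Y\cup Y'}\ge[S_Y,S_{Y'}]$.

The group $W_l$ has derived length at most $l$, so $(F_x\cap F_y)^{(l)}\le N_l$. Hence $S_{\{y\}}\ge W_m^{(l)}$ for each $y\neq x$. By induction $S_Y\ge W_m^{(l+i)}$ whenever $1\le|Y|\le2^i$. Since $p^l\le2^{pl}$, this applies to $Y=L_l\setminus\{x\}$ with $i=pl$. Thus $G\,\St(l+m)$ contains $\rist(x)^{((p+1)l)}$ for every $x\in L_l$. By Lemma~\ref{lem: commutators}(iii),
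$$R_{(2p+3)l}\le G\,\St(l+m_l).$$
Given a large $n$, take the least $l$ with $m_l\ge n$. Then $(2p+3)l\le b\log n$ for a suitable $b$ depending only on $p$, and the result follows.
\end{proof}

By \eqref{eq: consequence} we obtain $c_n(G)\le(n+1)n^b$ for large $n$. This proves Conjecture~\ref{conj: AV}.

\section{The layers of a random subgroup}
\label{sec: layers}

Proposition~\ref{prop: polynomial} provides elements with only two non-zero labels on a given level. Commutators with these elements lead to the optimal bound. In the next two subsections $\rho$ is arbitrary, and we fix $l<k$ such that
\begin{equation}
\label{eq: hypothesis}
R_l\le G\,\St(k+1).
\end{equation}
For $x\in L_k$ with ancestor $w\in L_l$, we define the space of \textit{exceptional} characters
$$E_x:=\{\eta\in H_x\mid\eta|_{N_{k+1}}\text{ is invariant under conjugation by }F_w\}.$$

\subsection{A commutator criterion}

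\begin{lemma}
\label{lem: criterion}
Assume \eqref{eq: hypothesis} and let $n>k$. Suppose that for every $x\in L_k$ the characters $\chi_{j,x}$, for $k<j<n$, are linearly independent modulo $E_x$. Then $R_k\le G\,\St(n)$.
\end{lemma}

\begin{proof}
Let $A:=W_{n-k}$, and let $S\le A^{L_k}$ be the image of $N_k$ under taking sections of depth $n-k$. We show that $S'=(A')^{L_k}$, which proves the lemma. By \eqref{eq: hypothesis} and \eqref{eq: consequence} we have the following.
\begin{itemize}
\item[$(\ast)$] If $x\ne y$ are vertices of $L_k$ with the same ancestor in $L_l$, then some $g\in N_k$ has label $1$ at $x$, label $-1$ at $y$ and label $0$ on the rest of $L_k$.
\end{itemize}

Fix $x\in L_k$. Characters vanishing on $N_{k+1}$ are exceptional, so the $\chi_{j,x}$ with $k<j<n$ are linearly independent on $N_{k+1}$. The character $\chi_{k,x}$ vanishes on $N_{k+1}$, but not on $N_k$, by $(\ast)$. Hence $S$ projects onto $A$ in each coordinate, by Lemma~\ref{lem: commutators}(i).

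Next we claim that the alternating forms
$$\omega_{j,x}(g,h):=\chi_{k,x}(g)\chi_{j,x}(h)-\chi_{j,x}(g)\chi_{k,x}(h),\qquad x\in L_k,\ k<j<n,$$
are linearly independent on $N_k$. Suppose not, and consider the space of all families $(c_{j,x})$ with $\sum c_{j,x}\omega_{j,x}=0$. By \eqref{eq: conjugation}, it is invariant under the action of $F$ on the index $x$. This action factors through a finite $p$-group, so the space contains a non-zero fixed vector $(c_{j,x})$. Put $\eta_x:=\sum_jc_{j,x}\chi_{j,x}$. Then $\eta_x^t=\eta_{x^t}$ for all $t\in F$.

Choose $x$ such that some $c_{j,x}$ is non-zero. Let $w\in L_l$ be its ancestor, let $t\in F_w$ and put $y:=x^t$. If $y\neq x$, take $g$ as in $(\ast)$. For every $h\in N_{k+1}$ we get
$$0=\sum_{j,u}c_{j,u}\,\omega_{j,u}(g,h)=\eta_x(h)-\eta_y(h).$$
Thus $\eta_x^t$ and $\eta_x$ agree on $N_{k+1}$, and this is also true if $y=x$. Hence $\eta_x\in E_x$, contrary to the hypothesis. The claim is proved.

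By Lemma~\ref{lem: commutators}(ii), the claim says that
\begin{equation}
\label{eq: lcs}
\gamma_i(A)^{L_k}=\gamma_i(S)\,\gamma_{i+1}(A)^{L_k}
\end{equation}
for $i=2$. Since $S$ projects onto each coordinate, we have $[\gamma_i(A)^{L_k},S]=\gamma_{i+1}(A)^{L_k}$. Taking commutators with $S$ therefore gives \eqref{eq: lcs} for all $i\ge2$. As $A$ is nilpotent, we conclude that $S'=(A')^{L_k}$.
\end{proof}

\subsection{Counting exceptional characters}

\begin{lemma}
\label{lem: exceptional}
Assume \eqref{eq: hypothesis} and put $\kappa:=p^2(k+2)(p^l+pk)$. Then $\dim E_x\le dp^l+k(\kappa+1)$ for every $x\in L_k$.
\end{lemma}

\begin{proof}
Let $w=u_l,u_{l+1},\dots,u_k=x$ be the ancestors of $x$ from level $l$ on. We first show that, for each $u=u_i$, the characters of $F_u$ vanishing on $N_{k+1}$ form a space of dimension at most $\kappa$. They are the characters of the image $P$ of $F_u$ in $W_{k+1}$.

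Let $\mathcal A$ consist of $u$, the vertices of $L_l$ other than $w$, and the vertices other than $u_h$ with the same parent as $u_h$, for $l<h\le i$. Every infinite ray from the root meets $\mathcal A$ exactly once, and $|\mathcal A|\le p^l+pk$. For $v\in\mathcal A$, the group $\rist(v)'$ fixes $u$ and lies in $R_l$. So its image lies in $P$ by \eqref{eq: hypothesis}. By Lemma~\ref{lem: commutators}(iii), the group $P'$ contains the image of $Z:=\prod_{v'}\rist(v')'$, where $v'$ runs over the $p^2|\mathcal A|$ grandchildren of the vertices in $\mathcal A$. These grandchildren have fewer than $p^2|\mathcal A|$ proper ancestors in total, and each of them carries at most $k+1$ level sums at levels up to $k$. By Lemma~\ref{lem: commutators}(i),
$$\dim H^1(P)\le\log|\Gamma_p:Z\,\St(k+1)|\le p^2|\mathcal A|+(k+1)p^2|\mathcal A|\le\kappa.$$

Now let $B_i\le H_{u_i}$ be the space of characters whose restriction to $N_{k+1}$ is $F_w$-invariant. Then $B_k=E_x$ and $\dim B_l\le\dim H_w\le dp^l$. It remains to show that $\dim B_{i+1}\le\dim B_i+\kappa+1$. This is clear if $F_{u_{i+1}}=F_{u_i}$. Otherwise take $s\in F_{u_i}\setminus F_{u_{i+1}}$. For $\eta\in B_{i+1}$, the character $\eta-\eta^s$ vanishes on $N_{k+1}$, since $s\in F_w$. So the $s$-invariant members of $B_{i+1}$ have codimension at most $\kappa$ in $B_{i+1}$. Among them, those that extend to $F_{u_i}$ have codimension at most 1 by Lemma~\ref{lem: restriction}(ii). Any such extension lies in $B_i$.
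\end{proof}

\subsection{Proofs of Theorems~\ref{thm: conjecture} and~\ref{thm: layers}}
In this subsection $G$ is random. We set $C:=b+3$, with $b$ as in Proposition~\ref{prop: polynomial}, and $n_k:=(d-1)e_k-k^C$.

\begin{proposition}
\label{prop: sharp}
Almost surely $R_k\le G\,\St(n_k)$ for all large $k$.
\end{proposition}

\begin{proof}
Let $k$ be large and put $l:=l(k+1)$, so that $l<k$ and $p^l\le(k+1)^b$. Consider the event that \eqref{eq: hypothesis} holds and $n_k>k$. It belongs to $\mathcal F_{k+1}$, which also determines $n_k$ and the spaces $E_x$. By Proposition~\ref{prop: polynomial} and Lemma~\ref{lem: orbits}, almost surely it holds for all large $k$.

On this event Lemma~\ref{lem: exceptional} gives $\dim E_x=O(k^{b+2})$, with a constant depending only on $p$ and $d$. So for large $k$ we have $\dim E_x\le k^C-2k$, and therefore
$$\dim H_x/E_x\ge n_k+2k.$$
Given $\mathcal F_{k+1}$, the characters $\chi_{j,x}$ with $k<j<n_k$ are independent and uniform in $H_x$, by Lemma~\ref{lem: uniform}. They are linearly dependent modulo $E_x$ with probability at most $p^{-2k}$. Summing over $x\in L_k$, the hypothesis of Lemma~\ref{lem: criterion} with $n=n_k$ fails with conditional probability at most $p^{-k}$. The result follows from the Borel--Cantelli lemma.
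\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: conjecture}]
By Lemma~\ref{lem: orbits} we have $n_k=(d-1)\mu p^k-k^C$ for large $k$. Given a large $n$, take the least $k$ with $n_k\ge n$. Then $p^k=O(n)$, and $R_k\le G\,\St(n)$ by Proposition~\ref{prop: sharp}. Hence $c_n(G)\le(n+1)p^k=O(n^2)$ by \eqref{eq: consequence}.
\end{proof}

The next lemma bounds the layers from above.

\begin{lemma}
\label{lem: upper}
Almost surely, if $G$ is level-transitive then for all large $k$ we have $M_j(G)\le V_{j,k}$ whenever $j\ge(d-1)p^{k-1}+3k$.
\end{lemma}

\begin{proof}
Condition on $\mathcal F_k$ and assume that $F$ is transitive on $L_k$. Fix $u\in L_k$ with parent $v$, choose $s\in F_v\setminus F_u$, and put $n:=(d-1)p^{k-1}+3k$. The operator $s-1$ on $H_u$ is nilpotent. Its cokernel has the same dimension as its kernel, which is at most $(d-1)p^{k-1}+1$ by Lemma~\ref{lem: restriction}(ii). By Lemma~\ref{lem: uniform}, the $n-k$ characters $\chi_{j,u}$ with $k\le j<n$ span this cokernel with probability at least $1-p^{1-2k}$. By the Borel--Cantelli lemma we may assume that they do.

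Then these characters generate $H_u$ as a module for $\langle s\rangle$. By \eqref{eq: conjugation}, they and their conjugates all vanish on $N_n$. So every character of $F_u$ vanishes on $N_n$. In particular, for $j\ge n$ the character $\chi_{j,u}$ vanishes on $N_j$. By transitivity this holds for all $u\in L_k$, which means that $M_j(G)\le V_{j,k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: layers}]
If $G$ is level-transitive then $e_k=p^k$. So (i) follows from Proposition~\ref{prop: sharp}, \eqref{eq: consequence} and Lemma~\ref{lem: upper}.

For (ii), recall that $k(j)$ is the least $k\geq 0$ with $j<(d-1)p^k$. Let $k\geq 0$ be least with $n\le(d-1)p^k$. Since $p^{k(j)}=1+(p-1)\sum_{i<k(j)}p^i$, we have
$$\sum_{j<n}p^{k(j)}=n+(p-1)\sum_{i<k}p^i\big(n-(d-1)p^i\big)=f_d(n).$$
By (i), we have $t_j(G)=p^{k(j)}$ for all large $j$ outside the intervals
$$(d-1)p^h-h^C\le j<(d-1)p^h+3(h+1),\qquad h\ge1.$$
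For large $h$, on the $h$th interval both $t_j(G)$ and $p^{k(j)}$ are at most $p^{h+1}$, by Proposition~\ref{prop: sharp} applied at level $h+1$. Only intervals with $p^h=O(n)$ contain some $j<n$. Together they contribute $O(n(\log n)^C)$ to the difference $c_n(G)-f_d(n)$.
\end{proof}

\subsection{Arbitrary finitely generated subgroups}

\begin{proof}[Proof of Proposition~\ref{prop: lower bound}]
Choose $\rho$ with image $G$, and let $k\ge0$ be least with $n\le(d-1)p^k$. Note that $k\le n$. For $0\le i\le k$, let $U_i\le H^1(N_k)$ be spanned by the restrictions of all the spaces $H_v$ with $v\in L_i$. Then $\dim U_0\le d$.

The children of $v\in L_i$ share one stabilizer $Q$. By the Schreier formula and Lemma~\ref{lem: restriction}(ii), the cokernel of $H_v\to H^1(Q)$ has dimension at most $(p-1)(d-1)p^i+1$. Therefore
$$\dim U_k\le d+\sum_{i<k}p^i\big((p-1)(d-1)p^i+1\big)\le d+(d-1)\frac{p^{2k}-1}{p+1}+p^k.$$
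The characters $\chi_{j,x}$, for $x\in L_k$ and $k\le j<n$, identify $\St(k)/R_k\St(n)$ with a vector space of dimension $p^k(n-k)$. Their restrictions to $N_k$ lie in $U_k$, so the image of $N_k$ in this space has dimension at most $\dim U_k$. Hence
$$c_n(G)\ge p^k(n-k)-\dim U_k\ge f_d(n)-(k+1)p^k-d.$$
The result follows, as $p^k\le pn$.
\end{proof}

\section{Random subgroups are free pro-$p$ groups}
\label{sec: free}

Theorem~\ref{thm: free} comes from a deterministic criterion, in which $F$ may be any free pro-$p$ group of finite rank. We use standard properties of corestriction; see \cite[Section 1.5]{NSW}.

\subsection{A criterion for faithfulness}

\begin{proposition}
\label{prop: faithful}
Suppose that, for every $k$ and every $u\in L_k$, the characters $\chi_{j,u}$ with $j\ge k$ span $H_u$. Then $\rho$ is injective.
\end{proposition}

\begin{proof}
Let $K:=\ker\rho$, and let $I_u$ be the augmentation ideal of $\Fp[[F_u]]$. We prove the following by induction on $c\ge0$.
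\begin{itemize}
\item[$(P_c)$] For every vertex $u$ and every finite $\Fp[[F_u]]$-module $M$ with $MI_u^c=0$, every continuous 1-cocycle $F_u\to M$ vanishes on $K$.
\end{itemize}
This suffices. Indeed, let $u$ be the root and apply $(P_c)$ to the cocycle $g\mapsto g-1$ with values in $\Fp[[F]]/I_u^c$. We get $K-1\subseteq\bigcap_cI_u^c=0$.

The statement $(P_0)$ is trivial. Assume $(P_c)$, let $u\in L_k$, write $I=I_u$, and let $MI^{c+1}=0$. Coboundaries take values in $MI$, so they vanish on $K$ by $(P_c)$. Thus $K$ acts trivially on $M$, and it is enough to show that the kernel $Z$ of the restriction $H^1(F_u,M)\to H^1(K,M)$ is everything. Put $\overline M:=M/MI$ and consider the exact sequence
$$H^1(F_u,MI)\longrightarrow H^1(F_u,M)\overset{\pi}{\longrightarrow}H^1(F_u,\overline M)=H_u\otimes\overline M.$$
By $(P_c)$ we have $Z\ge\ker\pi$. By the hypothesis, it remains to show that $\chi_{j,u}\otimes\overline m\in\pi(Z)$ for all $j\ge k$ and $\overline m\in\overline M$.

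Let $w\in L_j$ be below $u$. As $F_w$ is free pro-$p$, the homomorphism $\chi_{j,w}\otimes\overline m:F_w\to\overline M$ lifts to a cocycle $\zeta_w:F_w\to M$. If $w'$ is a child of $w$, then $F_{w'}=\ker\chi_{j,w}$. So $\zeta_w$ restricts to a cocycle $F_{w'}\to MI$. The module $MI$ is killed by $I_{w'}^c\subseteq I^c$, so $(P_c)$ for the vertex $w'$ shows that $\zeta_w$ vanishes on $K$.

Let $\cor$ denote corestriction from $F_w$ to $F_u$. Since $K$ is normal in $F_u$ and contained in $F_w$, the restriction of $\cor\zeta_w$ to $K$ is a sum of conjugates of the restriction of $\zeta_w$. Hence $\cor\zeta_w\in Z$. Corestriction is natural in the module, so
$$\pi(\cor\zeta_w)=(\cor\chi_{j,w})\otimes\overline m.$$

To compute $\cor\chi_{j,w}$, let $\mathcal T$ be a right transversal of $F_w$ in $F_u$. For $g\in F_u$ and $t\in\mathcal T$, let $t'\in\mathcal T$ represent the coset of $tg$. By \eqref{eq: cocycle},
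$$(\cor\chi_{j,w})(g)=\sum_{t\in\mathcal T}\chi_{j,w}(tgt'^{-1})=\sum_{t\in\mathcal T}\big(t(w)+g(w^t)-t'(w)\big)=\sum_{t\in\mathcal T}g(w^t).$$
This is the sum of the labels of $g$ over the $F_u$-orbit of $w$. Now let $w$ run over representatives of the $F_u$-orbits on the vertices of $L_j$ below $u$. The characters $\cor\chi_{j,w}$ add up to $\chi_{j,u}$. Hence $\chi_{j,u}\otimes\overline m\in\pi(Z)$, which proves $(P_{c+1})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: free}}
Let $u\in L_k$. By Lemma~\ref{lem: uniform}, given $\mathcal F_k$, the characters $\chi_{j,u}$ with $j\ge k$ form an infinite sequence of independent uniform vectors in the finite space $H_u$. Almost surely they span it. There are countably many vertices, so almost surely the hypothesis of Proposition~\ref{prop: faithful} holds. Then $\rho$ is injective and $G\cong F$.

Now let $v$ be any vertex. Taking sections at $v$ gives a homomorphism from the free pro-$p$ group $F_v$ to $\Gamma_p$. Its vertex stabilizers and level sums are the groups $F_u$ and the characters $\chi_{j,u}$ with $u$ below $v$. So it also satisfies the hypothesis of Proposition~\ref{prop: faithful}, and it is injective. Hence only the identity of $G$ fixes all the vertices below $v$.\qed

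\end{document}
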